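\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage{cite}
\usepackage{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{re}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}
\title[Overdetermined problems]{Overdetermined elliptic problems outside an unbounded set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study positive solutions of $\Delta u+f(u)=0$ outside a closed set $K\subset\R^n$, with zero Dirichlet data and constant Neumann data, where $f$ is of Allen--Cahn type or $f\equiv0$. We show that a convex $K$ is a half-space, a ball or a round cylinder. For these nonlinearities, the conjecture of Berestycki, Caffarelli and Nirenberg therefore holds for complements of convex sets in every dimension.

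The result comes from a symmetry theorem that needs no convexity: if some linear function tends to $-\infty$ at infinity on $K$, then $K$ is a ball. A version for periodic sets is also proved. We assume nothing about the topology of $K$ or its curvature at infinity.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the overdetermined problem
\begin{equation}\label{E1.1}
\left\{\begin{aligned}
\Delta u+f(u)=0,\quad u>0\quad &\mbox{in}\quad\Omega=\R^n\setminus K,\\
u=0,\quad |\nabla u|=c\quad&\mbox{on}\quad\partial\Omega,
\end{aligned}\right.
\end{equation}
where $n\geq2$, $c$ is a constant, $\Omega\neq\R^n$ is a connected open set of class $C^2$, and $u\in C^2(\overline\Omega)$. These regularity assumptions are local and carry no uniform bounds. We treat two cases.

In \emph{Case A}, we have $u\leq1$, and $f$ is a Lipschitz function on $[0,1]$ such that
\newline
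(H1) $f>0$ in $(0,1)$ and $f(1)=0$;
\newline
(H2) $f(t)\geq\delta_0t$ in $[0,t_0]$, for some $\delta_0>0$ and $t_0\in(0,1)$;
\newline
(H3) $f$ is nonincreasing in $[t_1,1]$, for some $t_1\in(0,1)$.
\newline
These conditions come from \cite{BCN}. The model is $f(u)=u-u^3$.

In \emph{Case B}, we have $f\equiv0$, and the growth of $u$ is not restricted. Then \eqref{E1.1} is the one-phase Bernoulli problem, and $\Omega$ is called an \emph{exceptional domain} \cite{HHP}.

In both cases $c>0$ by the Hopf lemma. In Case B we normalize $c=1$.

Serrin \cite{Se} proved that a bounded $\Omega$ is a ball. Berestycki, Caffarelli and Nirenberg \cite{BCN} conjectured that \emph{if $K$ is connected and \eqref{E1.1} has a bounded solution, then $\Omega$ is a half-space, a ball, a round cylinder, or the complement of one of them.}

Without further hypotheses the conjecture is false. Sicbaldi \cite{Sic} found periodic perturbations of a cylinder. Del Pino, Pacard and Wei \cite{PPW} found nonflat epigraphs for $n\geq9$, with $f$ of Allen--Cahn type. For $f(u)=u^p-u$, Ros, Ruiz and Sicbaldi \cite{RRS2} found examples in which $K$ is a small perturbation of a ball. So some condition on $f$ is needed even when $K$ is compact and convex.

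Two groups of positive results are close to ours. If $K$ is compact, then the method of moving planes shows that it is a ball, under suitable conditions on $f$ and on $u$ at infinity. This is due to Reichel \cite{Re1,Re2}, Aftalion and Busca \cite{AB} and Sirakov \cite{Sir}. If $\Omega$ is a globally Lipschitz epigraph and $f$ is of Allen--Cahn type, then $\Omega$ is a half-space. This is due to Farina and Valdinoci \cite{FV} for $n\leq3$, and to Wang and Wei \cite{WW} for all $n$. The latter paper also treats monotone solutions in general epigraphs for $n\leq8$. For the plane, see \cite{RRS1}.

The classification of exceptional domains was proposed by Hauswirth, H\'elein and Pacard \cite{HHP}. Planar domains of finite connectivity are classified in \cite{KLT,Tr}. In higher dimensions there are catenoidal examples \cite{LWW} and periodic perturbations of the exterior of a cylinder \cite{FMW,MWW}. Khavinson, Lundberg and Teodorescu \cite{KLT} conjectured that an exceptional domain homeomorphic to a half-space is a half-space.

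An unbounded convex set, such as a solid paraboloid or a capped half-cylinder, need not be a Lipschitz subgraph. To our knowledge, the conjecture of \cite{BCN} has been open for complements of convex sets. Our first result settles it in Cases A and B.

\begin{thm}\label{thm:1}
Let $u$ solve \eqref{E1.1} in Case A or Case B, and let $K$ be convex. Then, after a rigid motion, one of the following holds:

(i) $K=\{x_n\leq0\}$, and $u$ depends only on $x_n$;

(ii) $K=\{(y,z)\in\R^{n-m}\times\R^m:|z|\leq\rho\}$ with $2\leq m\leq n$ and $\rho>0$, and $u$ depends only on $|z|$.
\end{thm}

Convexity is used only to verify the following weaker conditions.

\begin{defn}\label{def:1}
Let $1\leq m\leq n$. Write $x=(y,z)\in\R^{n-m}\times\R^m$ and $\pi(x)=z$.

(i) $K$ is \emph{periodic in $y$} if it is invariant under a lattice of rank $n-m$ in $\R^{n-m}\times\{0\}$. For $m=n$ this is no restriction.

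(ii) A unit vector $e\in\{0\}\times\R^m$ is a \emph{proper direction} of $K$ if $\pi(K\cap\{x\cdot e\geq\lambda\})$ is bounded for every $\lambda\in\R$.
\end{defn}

\begin{thm}\label{thm:2}
Let $u$ solve \eqref{E1.1} in Case A or Case B. Suppose that $K$ is periodic in $y$ and has a proper direction. Then one of the following holds:

(i) $m=1$, and $K$ is a half-space;

(ii) $\pi(K)$ is a closed ball with some center $z_0\in\R^m$. Moreover, $u$ depends only on $y$ and $|z-z_0|$, and it is nondecreasing in $|z-z_0|$.
\end{thm}

Taking $m=n$, we see that in the exterior symmetry theorem it is enough to control $K$ from one side.

\begin{cor}\label{cor:1}
Let $u$ solve \eqref{E1.1} in Case A or Case B. If $K\cap\{x_n\geq\lambda\}$ is bounded for every $\lambda$, then $K$ is a ball and $u$ is radial.
\end{cor}

\begin{re}
By Corollary \ref{cor:1}, an unbounded $K$ cannot lie in a closed convex cone that contains no line. In particular, it cannot lie within bounded distance of a ray. This is the analogue of Meeks' theorem \cite{Me} on the nonexistence of one-ended surfaces of nonzero constant mean curvature. Results of that type in which $\Omega$, rather than $K$, is narrow are proved in \cite{RS}. The corollary also excludes $\Omega=\{x_n>g(x')\}$ whenever $g\to-\infty$ at infinity, at any rate and in any dimension.

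In Theorem \ref{thm:2}(ii), $u$ may depend on $y$, as the examples of \cite{FMW,MWW} show. We obtain the conjecture of \cite{KLT} when $K$ is convex or as in Corollary \ref{cor:1}, and we make no claim about it in general.
\end{re}

Moving planes in a proper direction give either a plane of symmetry or a solution that is monotone in all of $\R^n$. The main point is to rule out the second possibility without curvature estimates. We do so by showing that the area of $\partial\Omega$ would be small compared with the Dirichlet energy, which turns out to be impossible.

\medskip
\textbf{Notations}

(1) $x=(x',x_n)$. $B_r(x)$ is the open ball, and $B_r=B_r(0)$.

(2) $H_\lambda=\{x_n>\lambda\}$, $T_\lambda=\{x_n=\lambda\}$ and $x^\lambda=(x',2\lambda-x_n)$.

(3) $u$ is extended by zero in $K$. We set $q=|\nabla u|$ and $d(x)=\dist(x,K)$.

(4) $\nu=\nabla u/q$ where $q\neq0$. On $\partial\Omega$, this is the unit normal pointing into $\Omega$.

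(5) $\sigma$ is the surface measure of $\partial\Omega$. Thus $\Delta u=c\,\sigma-f(u)\chi_\Omega$ in $\R^n$ in the sense of distributions.

(6) $L$ is a Lipschitz constant of $f$, $W(t)=\int_t^1f(s)\,ds$, and $c_*=\sqrt{2W(0)}$. In Case B, we have $W\equiv0$ and $c_*=0$, and we put $t_1=0$.

\medskip
Section 2 recalls some classical tools and proves the basic estimates. Section 3 deals with domains that contain a half-space, and Section 4 with monotone solutions in such domains. Theorem \ref{thm:2} is proved in Section 5, and Theorem \ref{thm:1} in Section 6.

\section{Preliminaries}

We use the strong maximum principle and the Hopf lemma for continuous functions $w\geq0$ satisfying $\Delta w\leq Lw$ in the sense of distributions. We also need three classical facts. The first is the Phragm\'en--Lindel\"of principle. The second is Serrin's corner lemma \cite[Lemma 2]{Se}, applied to $e^{-\sqrt Lx_n}w$. The third is unique continuation \cite{Ar}.

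\begin{pro}\label{pro:2.1}
(1) Let $w\in C(\overline{H_\lambda})$ be nonnegative and subharmonic in $H_\lambda$. If $w=0$ on $T_\lambda$ and $w=o(|x|)$ at infinity, then $w\equiv0$.

(2) Let $D^*$ be a $C^2$ domain whose normal at $P\in\partial D^*\cap T_\lambda$ is orthogonal to $e_n$, and let $D=D^*\cap H_\lambda$. Let $w\in C^2(\overline D)$ satisfy $w(P)=0$, and $w>0$, $\Delta w\leq Lw$ in $D$. Then $\nabla w(P)$ and $D^2w(P)$ do not both vanish.

(3) If $v\in W^{2,\infty}_{loc}(\R^n)$ satisfies $|\Delta v|\leq L|v|$ and vanishes in a nonempty open set, then $v\equiv0$.
\end{pro}

From now on, $u$ solves \eqref{E1.1} in Case A or Case B.

\begin{lemma}\label{le:2.2}
(1) If $K+a=K$ for some $a\in\R^n$, then $u(\cdot+a)=u$.

(2) $u$ is globally Lipschitz in $\R^n$.

(3) In Case A, $u(x)\to1$ uniformly as $d(x)\to+\infty$.
\end{lemma}

\begin{proof}
(1) The function $v=u(\cdot+a)-u$ has zero Cauchy data on $\partial\Omega$ and vanishes in $K$. So Proposition \ref{pro:2.1}(3) applies.

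(2) Fix $x\in\Omega$ and write $d=d(x)$. Let $h$ be harmonic in $B_d(x)$ with $h=u$ on $\partial B_d(x)$. Then $0\leq h\leq u\leq h+d^2\sup f$. The Harnack inequality gives
\[
u(\xi)\geq h(\xi)\geq2^{1-n}\Big(1-\frac{|\xi-x|}{d}\Big)h(x),\qquad\xi\in B_d(x).
\]
Letting $\xi$ tend radially to a point of $\partial B_d(x)\cap\partial\Omega$, we get $h(x)\leq2^{n-1}c\,d$. Hence $u\leq Cd$ in $\Omega$; in Case A we use $u\leq1$ when $d\geq1$. Now apply the interior gradient estimate in the ball centered at $x$ of radius $\min(d,1)/2$ in Case A, and of radius $d/2$ in Case B.

(3) Choose $R$ such that the first Dirichlet eigenvalue $\lambda_1$ of $B_R$ is less than $\delta_0$. Let $d(x)>R$, and let $\phi$ be the first eigenfunction of $B_R(x)$ with $\phi(x)=\max\phi=1$. Let $t>0$ be the largest number with $t\phi\leq u$. Equality holds at an interior point. If $t\leq t_0$, then $\Delta(u-t\phi)\leq(\lambda_1-\delta_0)u<0$ at that point, which is impossible at a minimum. Thus $u(x)>t_0$.

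Let $\ell\geq t_0$ be the lower limit of $u$ as $d\to+\infty$. Suitable translates of $u$ converge in $C^2_{loc}$ to an entire solution that attains its minimum $\ell$. Hence $f(\ell)\leq0$, and $\ell=1$.
\end{proof}

\section{Domains that contain a half-space}

In this section we assume that
\begin{equation}\label{E3.1}
0\in K\subseteq\{x_n\leq0\},\qquad K\neq\{x_n\leq0\}.
\end{equation}
Then $\nu(0)=e_n$. Since $\Omega$ is connected, $u$ does not vanish identically on $T_0$.

The first lemma uses the sliding method as in \cite{BCN}.

\begin{lemma}\label{le:3.1}
In Case A, \eqref{E3.1} implies $c>c_*$.
\end{lemma}

\begin{proof}
Let $\varphi$ solve $\varphi''+f(\varphi)=0$ with $\varphi(0)=0$ and $\varphi'(0)=c_*$. It increases to $1$ on $[0,+\infty)$. For small $\epsilon>0$, the solution with initial slope $(c_*^2-2W(1-\epsilon))^{1/2}$ reaches $1-\epsilon$ in finite time with zero slope. We continue it by the constant $1-\epsilon$ and call it $\varphi_\epsilon$. Then $\varphi_\epsilon\in C^{1,1}$, $\varphi_\epsilon''+f(\varphi_\epsilon)\geq0$, and $\varphi_\epsilon\to\varphi$ locally uniformly as $\epsilon\to0$.

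By Lemma \ref{le:2.2}(3), the number
\[
s_*:=\inf\{s>0:\ u\geq\varphi_\epsilon(x_n-s)\ \mbox{in}\ H_s\}
\]
is finite. Suppose that $s_*>0$. The infimum of $u-\varphi_\epsilon(x_n-s_*)$ over $H_{s_*}$ is zero, because otherwise we could decrease $s_*$, both functions being Lipschitz. Along a minimizing sequence, $x_n$ stays bounded by Lemma \ref{le:2.2}(3).

Translating in $x'$ and passing to a limit, we obtain a solution $\bar u\geq0$ of the equation in $H_0$. It tends to $1$ as $x_n\to+\infty$, so it is positive. It touches $\varphi_\epsilon(x_n-s_*)$ from above at a point of $\overline{H_{s_*}}$, and by positivity this point is not on $T_{s_*}$. The strong maximum principle gives $\bar u=\varphi_\epsilon(x_n-s_*)\leq1-\epsilon$ in $H_{s_*}$, a contradiction.

Thus $s_*=0$. Letting $\epsilon\to0$, we get $u\geq\varphi(x_n)$ in $H_0$. The two functions are not identical, so the Hopf lemma at the origin gives $c>c_*$.
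\end{proof}

In Case B, we need to compare the growth of $u$ on the two sides of $T_0$. We start from a standard fact of potential theory.

\begin{lemma}\label{le:3.2}
Let $v\geq0$ be Lipschitz and superharmonic in $H_0$, and let $\gamma=\inf_{H_0}v/x_n$. Then $v=\gamma x_n+o(|x|)$ at infinity.
\end{lemma}

\begin{proof}
Subtracting $\gamma x_n$, we may assume that $\gamma=0$. Suppose that the conclusion fails. Since $v$ is Lipschitz, there are $\delta>0$, $r_k\to+\infty$ and points $P_k$ such that
\[
|P_k|\leq2r_k,\qquad P_k\cdot e_n\geq2\delta r_k,\qquad v\geq\delta r_k\quad\mbox{in}\quad B_{\delta r_k}(P_k).
\]
Let $G$ be the Green function of $H_0$. By the maximum principle, $v\geq c_1r_k^{n-1}G(\cdot,P_k)$ outside these balls. Hence $v\geq c_2x_n$ in $H_0\cap B_{\delta r_k}$. The constants $c_1,c_2>0$ do not depend on $k$, which contradicts $\gamma=0$.
\end{proof}

The next proof passes to the limit in the inner variation identity, as is usual for the Bernoulli problem (see \cite{KrW}).

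\begin{lemma}\label{le:3.3}
In Case B, \eqref{E3.1} implies that there is $\alpha\in[0,1)$ with
\begin{equation}\label{E3.2}
u(x)=\alpha|x_n|+o(|x|)\qquad\mbox{as}\quad|x|\to+\infty.
\end{equation}
\end{lemma}

\begin{proof}
The function $u$ is harmonic in $H_0$ and subharmonic in $\R^n$. We apply Lemma \ref{le:3.2} to $u$ and to $2\|q\|_\infty x_n+u(x)-u(x',-x_n)$. It follows that, locally uniformly as $r\to+\infty$,
\[
u_r(x):=r^{-1}u(rx)\to U(x):=\alpha x_n^++\beta x_n^-,
\]
where $\alpha,\beta\geq0$. The harmonic function $u-\alpha x_n$ is nonnegative and not identically zero in $H_0$. By the Hopf lemma at the origin, $\alpha<1$.

We have $\Delta(u_r^2)=2|\nabla u_r|^2$ and $\Delta(U^2)=2|\nabla U|^2$ in the sense of distributions. Together with weak convergence, this gives $\nabla u_r\to\nabla U$ in $L^2_{loc}$. From $\Delta u=\sigma$ and the Lipschitz bound, we get $\sigma(B_r)\leq Cr^{n-1}$. So the sets $r^{-1}\Omega$ have locally uniformly bounded perimeter. Along a subsequence, their characteristic functions converge in $L^1_{loc}$ to a function $\chi$ with values in $\{0,1\}$. Clearly $\chi=1$ in $H_0$.

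The vector field $(q^2+1)e_n-2\,\partial_nu\,\nabla u$ is divergence free in $\Omega$ and tangent to $\partial\Omega$. Therefore
\[
\int_{\R^n}(q^2+\chi_\Omega)\,\partial_n\psi-2\,\partial_nu\,\nabla u\cdot\nabla\psi=0,\qquad\psi\in C_c^1(\R^n).
\]
Rescaling and passing to the limit, we find that $\chi-(\partial_nU)^2$ does not depend on $x_n$. Hence $\chi=1-\alpha^2+\beta^2$ almost everywhere in $\{x_n<0\}$. This number is positive, so it equals $1$. Thus $\beta=\alpha$.
\end{proof}

\section{The solution is not monotone provided \eqref{E3.1} holds}

The following lemma is the main estimate. Step 1 of its proof gives an inequality of Sternberg--Zumbrun type \cite{SZ}; such inequalities were used for overdetermined problems in \cite{FV}. In Step 2, we integrate the positive part of Modica's function \cite{Mo} against the unit normal of the level sets.

\begin{lemma}\label{le:4.1}
Suppose that $\partial_nu\geq0$ and $\partial_nu\not\equiv0$. Then, for every compactly supported Lipschitz function $\eta$,
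\begin{equation}\label{E4.1}
(c^2-c_*^2)\int\eta^2\,d\sigma\leq(2\sqrt n+2)\Big(\int_\Omega q^2\eta^2\Big)^{1/2}\Big(\int_\Omega q^2|\nabla\eta|^2\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $c>c_*$. Write $u_i=\partial_iu$. The proof has two steps.

\textit{Step 1.} We show that $q>0$ in $\overline\Omega$, and that
\begin{equation}\label{E4.2}
\int_\Omega q^2|\nabla\nu|^2\eta^2\leq\int_\Omega q^2|\nabla\eta|^2.
\end{equation}

Since $q$ is constant on $\partial\Omega$, the vector $D^2u\,\nu$ is normal there. That is,
\begin{equation}\label{E4.3}
\partial_\nu u_i=c^{-1}u_{\nu\nu}\,u_i\qquad\mbox{on}\quad\partial\Omega.
\end{equation}
We have $u_i\in W^{2,p}_{loc}(\Omega)$ for every finite $p$, and $|\Delta u_n|\leq Lu_n$. The strong maximum principle gives $u_n>0$ in $\Omega$. By \eqref{E4.3} and the Hopf lemma, $u_n>0$ on $\partial\Omega$ as well. So $\nu$ and $\rho:=q/u_n$ belong to $C^1(\overline\Omega)$.

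Since $u$ has no critical points, $\Delta u_i=-f'(u)u_i$ almost everywhere. Hence the vector fields
\[
X_i:=u_n\nabla u_i-u_i\nabla u_n=u_n^2\,\nabla(\rho\nu_i)
\]
are divergence free. They are continuous in $\overline\Omega$, and tangent to $\partial\Omega$ by \eqref{E4.3}. We test $X_i$ with $\rho\nu_i\eta^2$ and sum over $i$. Using $|\nu|=1$, we get
\[
\int_\Omega u_n^2\big(\rho^2|\nabla\nu|^2\eta^2+|\nabla\rho|^2\eta^2+2\rho\eta\,\nabla\rho\cdot\nabla\eta\big)=0.
\]
The sum of the last two terms in the bracket is at least $-\rho^2|\nabla\eta|^2$. This proves \eqref{E4.2}.

\textit{Step 2.} Let $\kappa:=\dv\nu$ and $\mathcal P:=q^2-2W(u)$. The equation reads $\partial_\nu q+\kappa q=-f(u)$, so that
\[
\partial_\nu\mathcal P=2q\,\partial_\nu q+2f(u)q=-2\kappa q^2.
\]
Therefore $\dv(\mathcal P^+\nu)=(\mathcal P-2q^2)\kappa\,\chi_{\{\mathcal P>0\}}$ almost everywhere. Since $W\geq0$, we have $\mathcal P^+\leq q^2$, and hence
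\[
|\dv(\mathcal P^+\nu)|\leq2q^2|\kappa|\leq2\sqrt n\,q^2|\nabla\nu|.
\]
On $\partial\Omega$ we have $\mathcal P=c^2-c_*^2$. By the divergence theorem,
\[
(c^2-c_*^2)\int\eta^2\,d\sigma=-\int_\Omega\dv(\eta^2\mathcal P^+\nu)
\leq2\sqrt n\int_\Omega q^2|\nabla\nu|\eta^2+2\int_\Omega q^2|\eta||\nabla\eta|.
\]
Now \eqref{E4.1} follows from the Cauchy--Schwarz inequality and \eqref{E4.2}.
\end{proof}

The two parts of the next proof have precedents. For monotone solutions in epigraphs, the constant $c$ is identified in \cite{WW}. In Case B, sublinear growth could also be excluded by the nondegeneracy theorem of Kamburov and Wang \cite{KW} for stable solutions. We derive what we need directly from Lemma \ref{le:4.1}.

\begin{thm}\label{thm:4.2}
If \eqref{E3.1} holds, then $u$ is not nondecreasing in $x_n$.
\end{thm}

\begin{proof}
Suppose that $\partial_nu\geq0$. Since $u(0)=0<u(e_n)$, Lemma \ref{le:4.1} applies. Step 1 treats Case A, and the other two steps treat Case B.

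\textit{Step 1. Case A.}

By Lemma \ref{le:3.1}, $c>c_*$. For $R>0$, let $\zeta(x)=e^{-2|x|/R}$. We use \eqref{E4.1} with $\eta=(e^{-|x-a|/R}-\epsilon)^+$, where $a\in\R^n$, and let $\epsilon\to0$. This gives
\[
(c^2-c_*^2)\,\zeta*\sigma\leq\frac{2\sqrt n+2}{R}\,\zeta*q^2\qquad\mbox{in}\quad\R^n.
\]
The right side is bounded, because $q$ is bounded. Fix $R$ so large that $c\,\zeta*\sigma\leq\zeta*q^2$.

In the sense of distributions,
\[
\Delta(1-u)^2=2q^2+2(1-u)f(u)\chi_\Omega-2c\,\sigma\geq2q^2-2c\,\sigma.
\]
Hence $V:=\zeta*(1-u)^2$ is a positive, bounded, subharmonic function in $\R^n$. By Lemma \ref{le:2.2}(3), $V\to0$ as $x_n\to+\infty$, uniformly in $x'$. So, for every $a\in\R^n$,
\[
V(a)\leq\limsup_{r\to+\infty}\frac1{|B_r|}\int_{B_r(a)}V\leq\frac12\sup_{\R^n}V.
\]
This forces $V\equiv0$, a contradiction.

\textit{Step 2. Case B: an upper bound for the energy.}

By monotonicity, $\alpha=0$ in \eqref{E3.2}. Thus $u=o(|x|)$. Let $M(r)$ be the mean of $u$ over $\partial B_r$, and set
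\[
E(r):=\int_{B_r}q^2,\qquad S(r):=\sup_{B_r}u.
\]
We have
\begin{equation}\label{E4.4}
\sigma(B_r)\leq\frac CrE(2r),\qquad E(r)\leq Cr^{n-2}S(2r)^2,\qquad S(r)\leq CM(2r).
\end{equation}
The first inequality follows from \eqref{E4.1}. The other two hold for every nonnegative subharmonic function. Since $M'(r)=\sigma(B_r)/|\partial B_r|$, we deduce from \eqref{E4.4} that
\[
M(2r)-M(r)\leq Cr^{2-n}\sigma(B_{2r})\leq\frac CrM(16r)^2.
\]
Let $s(r):=\sup_{t\geq r}M(t)/t$, which tends to zero as $r\to+\infty$. For large $r$, we obtain
\[
s(2r)\leq\frac12s(r)+Cs(r)^2\leq\frac23s(r).
\]
Since $2/3<2^{-1/2}$, it follows that $s(r)=O(r^{-1/2})$. By \eqref{E4.4},
\begin{equation}\label{E4.5}
E(r)=O(r^{n-1})\qquad\mbox{as}\quad r\to+\infty.
\end{equation}

\textit{Step 3. Case B: a lower bound for the energy.}

Let $h$ be harmonic in $B_r$ with $h=u$ on $\partial B_r$. Then
\[
\int_{B_r}|\nabla(u-h)|^2=\int_{B_r}(h-u)\,d\sigma\leq S(r)\,\sigma(B_r)\leq C\frac{S(r)}rE(2r).
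\]
Since $|\nabla h|^2$ is subharmonic and $h$ minimizes the Dirichlet integral, we also have $\int_{B_{\theta r}}|\nabla h|^2\leq\theta^nE(r)$ for $\theta\in(0,1)$. Consequently,
\[
E(\theta r)\leq\Big(2\theta^n+C\frac{S(r)}r\Big)E(2r).
\]
Fix $\theta$ with $3\theta^n\leq(\theta/2)^{n-1/2}$. As $S(r)/r\to0$, we get $E(2r)\geq(2/\theta)^{n-1/2}E(\theta r)>0$ for all large $r$. By iteration, $E(r_k)\geq c_0r_k^{n-1/2}$ for some $c_0>0$ and some sequence $r_k\to+\infty$. This contradicts \eqref{E4.5}.
\end{proof}

\section{Proof of Theorem \ref{thm:2}}

The next lemma adapts the moving plane argument for exterior domains \cite{Se,Re2,Sir} to unbounded sets $K$.

\begin{lemma}\label{le:5.1}
Suppose that $K$ is periodic in $y$, that $e_n$ is a proper direction, and that $K$ is not a half-space. Then there is $\lambda\in\R$ such that $u(x)=u(x^\lambda)$ in $\R^n$, and $u$ is nondecreasing in $x_n$ in $H_\lambda$.
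\end{lemma}

\begin{proof}
By Lemma \ref{le:2.2}(1), $u$ is periodic in $y$. The sets $K\cap\overline{H_\mu}$ are compact modulo the lattice, so $x_n$ attains its maximum on $K$. After a translation, \eqref{E3.1} holds. For $\mu\in\R$, let
\[
w_\mu(x):=u(x)-u(x^\mu),\qquad N_\mu:=\{x\in H_\mu:u(x)\leq t_1\}.
\]
The set $\{u\leq t_1\}$ lies within bounded distance of $K$. In Case A this follows from Lemma \ref{le:2.2}(3), and in Case B the set equals $K$. Hence $\pi(N_\mu)$ is bounded for every $\mu$, and $N_\mu$ is empty for large $\mu$. The rest of the proof has four steps.

\textit{Step 1. If $w_\mu\geq0$ in $N_\mu$, then $w_\mu\geq0$ in $H_\mu$.}

Wherever $w_\mu<0$ in $H_\mu$, we have $t_1<u(x)<u(x^\mu)$. So $x$ and $x^\mu$ lie in $\Omega$, and
\[
\Delta w_\mu(x)=f(u(x^\mu))-f(u(x))\leq0.
\]
Thus $\max(-w_\mu,0)$ is subharmonic in $H_\mu$, and it vanishes on $T_\mu$. It is bounded in Case A, and it is $o(|x|)$ in Case B by Lemma \ref{le:3.3}. The claim follows from Proposition \ref{pro:2.1}(1).

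\textit{Step 2. The critical plane.}

Define
\[
\lambda:=\inf\{s:\ w_\mu\geq0\ \mbox{in}\ H_\mu\ \mbox{for all}\ \mu\geq s\}.
\]
Step 1 shows that $\lambda<+\infty$. By the definition of $\lambda$, $u$ is nondecreasing in $x_n$ in $\{x_n>\lambda\}$. So $\lambda>-\infty$ by Theorem \ref{thm:4.2}.

By continuity, $w:=w_\lambda\geq0$ in $H_\lambda$. In particular, the reflection of $K\cap H_\lambda$ lies in $K$, and $w=0$ on $K\cap H_\lambda$. We have to show that $w\equiv0$. Suppose that this is not so.

The set $\Omega\cap H_\lambda$ is connected, since it contains the upward vertical ray from each of its points and $H_0\subset\Omega$. As $f(0)\geq0$, we have $\Delta u\geq-f(u)$ in $\R^n$. Hence $\Delta w\leq Lw$ in $\Omega\cap H_\lambda$. The strong maximum principle and the Hopf lemma give
\begin{equation}\label{E5.1}
w>0\quad\mbox{in}\quad\Omega\cap H_\lambda,\qquad\partial_nu>0\quad\mbox{on}\quad\Omega\cap T_\lambda.
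\end{equation}

\textit{Step 3. We show that}
\begin{equation}\label{E5.2}
P^\lambda\in\Int K\quad\mbox{for}\quad P\in K\cap H_\lambda,\qquad\partial_nu>0\quad\mbox{on}\quad\partial\Omega\cap T_\lambda.
\end{equation}

If the first assertion fails at $P$, then $P$ and $P^\lambda$ both lie on $\partial\Omega$. Near $P$, the set $K$ is contained in its reflection, so the two boundaries have the same normal at $P$. The Neumann condition gives $w(P+t\nu(P))=o(t)$ as $t\to0^+$. This contradicts \eqref{E5.1} and the Hopf lemma.

Now let $P\in\partial\Omega\cap T_\lambda$. If $\nu_n(P)<0$, then $P+te_n\in K$ and $P-te_n\in\Omega$ for small $t>0$, which contradicts $w\geq0$. Hence $\partial_nu\geq0$ on $\partial\Omega\cap T_\lambda$.

Suppose that $\partial_nu(P)=0$. Then $\partial\Omega$ meets $T_\lambda$ orthogonally at $P$, and $\partial_nu$ attains its minimum over $\partial\Omega\cap T_\lambda$ there. So $\partial_\tau\partial_nu(P)=0$ for every $\tau$ tangent to this intersection. Also $\partial_\nu\partial_nu(P)=0$, because $e_n$ is tangent to $\partial\Omega$ at $P$ and $q$ is constant on $\partial\Omega$. It follows that $\partial_i\partial_nu(P)=0$ for all $i<n$.

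The set $D:=\{x\in H_\lambda:x^\lambda\in\Omega\}$ is contained in $\Omega$, and $w\in C^2(\overline D)$ is positive in $D$. At $P$, the only derivatives of $w$ of order at most two that do not vanish by symmetry are $2\partial_nu$ and $2\partial_i\partial_nu$ with $i<n$. We have just seen that these vanish too. This contradicts Proposition \ref{pro:2.1}(2), and \eqref{E5.2} follows.

\textit{Step 4. The plane can be lowered.}

By Step 1 and the definition of $\lambda$, there are $\mu_k\uparrow\lambda$ and $P_k\in N_{\mu_k}$ with
\begin{equation}\label{E5.3}
u(P_k)<u(P_k^{\mu_k}).
\end{equation}
The points $\pi(P_k)$ are bounded. Using periodicity, we may assume that $P_k\to P\in\overline{H_\lambda}$. Then $w(P)\leq0$.

If $P\in H_\lambda$, then $P\in K$ by \eqref{E5.1}, and $P^\lambda\in\Int K$ by \eqref{E5.2}. So $u(P_k^{\mu_k})=0$ for large $k$, contrary to \eqref{E5.3}.

If $P\in T_\lambda$, then $u$ is nondecreasing in $x_n$ in a ball around $P$. This is clear for $P\in\Int K$, and it follows from \eqref{E5.1} and \eqref{E5.2} otherwise. Both $P_k$ and $P_k^{\mu_k}$ lie in this ball for large $k$, again contrary to \eqref{E5.3}.

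We conclude that $w\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
A half-space that is periodic in $y$ has a proper direction only when $m=1$. So we may assume that $K$ is not a half-space.

Rotating $\R^m$, we may take the proper direction to be $e_n$. By Lemma \ref{le:5.1}, $K$ is the union of $K\cap\overline{H_\lambda}$ and its reflection. Hence $\pi(K)$ is compact.

Every unit vector $e\in\{0\}\times\R^m$ is now a proper direction, and Lemma \ref{le:5.1} provides a hyperplane of symmetry orthogonal to $e$. The corresponding reflection of $\R^m$ preserves $\pi(K)$. It therefore fixes the center $z_0$ of the smallest closed ball containing $\pi(K)$.

These reflections generate the orthogonal group about $z_0$. Thus $u$ depends only on $y$ and $|z-z_0|$, and by Lemma \ref{le:5.1} it is nondecreasing in $|z-z_0|$. In particular, $\pi(K)$ is a ball centered at $z_0$.
\end{proof}

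\section{Proof of Theorem \ref{thm:1}}

After a rotation, $K=\R^{n-m}\times K_0$, where $m\geq1$ and $K_0\subset\R^m$ is a closed convex set that contains no line. By Lemma \ref{le:2.2}(1), $u$ does not depend on $y$.

The recession cone of $K_0$ is closed and convex, and it contains no line. So there is a unit vector $e\in\R^m$ such that $e\cdot v<0$ for every nonzero $v$ in this cone. Each nonempty set $K_0\cap\{z\cdot e\geq\lambda\}$ then has trivial recession cone, and is therefore bounded. Hence $(0,e)$ is a proper direction of $K$.

By Theorem \ref{thm:2}, either $K$ is a half-space, or $K_0$ is a ball and $u$ is radial about its center. In the second case $m\geq2$, because $\Omega$ is connected. This proves Theorem \ref{thm:1}. \qed

\end{document}
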